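\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Int}{int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\bf\LARGE Minimal maps in a given homotopy class}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent A continuous self-map of a compact space is minimal if all its forward orbits are dense. A minimal map of a closed manifold of positive dimension has no periodic points, so the Lefschetz numbers of all its iterates vanish.

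We prove that on a closed $2$-connected smooth manifold of dimension at least $10$ there is no other obstruction. Every self-map whose iterates have zero Lefschetz numbers, whatever its degree, is homotopic to a minimal, uniquely ergodic map of zero entropy. In particular, such a manifold admits a minimal map if and only if it admits a map without periodic points.

We first deform the map so that all its orbits converge to one circle. Using the Bestvina--Walsh theory of maps with simply connected fibres, we then make it reversible along long orbits of arcs. This is enough reversibility for approximation by conjugation.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

It is an old problem of topological dynamics to decide which compact manifolds carry a minimal map and, more precisely, which homotopy classes contain one. There is a classical necessary condition. By the Lefschetz theorem, a map $f$ homotopic to a minimal map satisfies
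\begin{equation}
L(f^k)=0,\qquad k=1,2,\dots. \tag{L}
\end{equation}
In this article we prove that (L) is also sufficient on closed $2$-connected smooth manifolds of dimension at least $10$ (Theorem \ref{main}). Three features distinguish this result from the constructions discussed below:
\begin{itemize}
\item[1)] no group action, flow or product structure on the manifold is assumed,
\item[2)] every homotopy class is covered, including those of degree $|d|\geq2$,
\item[3)] the condition is necessary and sufficient, and is read off from rational homology.
\end{itemize}

\textbf{Example.} Take a product of maps of degrees $1$ and $4$ on $S^3\times S^8$, and a product of two maps of degree $2$ on $S^4\times S^7$. Both products have degree $4$, so they can be glued to a self-map $f$ of
$$M=(S^3\times S^8)\,\#\,(S^4\times S^7).$$
Here $L(f^k)=1-1+2^k-2^k+4^k-4^k=0$. Under a smooth map homotopic to $f$ every regular value has at least four preimages. Under a minimal map, on the other hand, a generic point has exactly one preimage \cite{KST}. Thus the class of $f$ contains no homeomorphism and no smooth minimal map. Nevertheless it contains a minimal map.
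\medskip

The existence problem is solved in low dimensions. The minimal maps of the circle are conjugate to irrational rotations \cite{AuK}, and Blokh, Oversteegen and Tymchatyn \cite{BOT} proved that the torus and the Klein bottle are the only compact connected surfaces with a minimal map. In higher dimensions the basic result is due to Fathi and Herman \cite{FH}. Developing the method of Anosov and Katok \cite{AK}, they obtained minimal, uniquely ergodic diffeomorphisms on manifolds with a locally free circle action. Further examples are skew products \cite{GW}. Noninvertible minimal maps of the torus were found in \cite{KST}, and Boro\'nski and Kozlowski \cite{BK} showed that a compact manifold of dimension at least two with a minimal homeomorphism also has a noninvertible minimal map. These constructions start from a symmetry or from a system which is already minimal.

Maps satisfying (L) are known as Lefschetz periodic point free maps, see \cite{GKNS}. For the manifolds considered here, Jezierski's Wecken theorem \cite{Je} removes from such a map the periodic points of any prescribed finite set of periods. Our theorem removes all periods at once and, beyond that, all nonempty proper closed invariant sets.

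The last step of our proof is the category argument of \cite{FH}. The difficulty lies in finding suitable conjugacies. A conjugacy which moves a point far away can leave the map almost unchanged only if it also moves the preimages of that point in a coherent way, and a map of nonzero degree has preimages everywhere. We deal with this by means of the Bestvina--Walsh theorem, in the controlled form of Bryant, Ferry and Mio \cite{BFM}. We also use Asimov's round handles \cite{As}, Almkvist's computation of $K_0$ of endomorphisms \cite{Al}, and half-handles \cite{BNR}. The idea of fitting a map to a handle decomposition comes from Shub and Sullivan \cite{SS}, and $K$-theory of endomorphisms was used in that context by Franks and Shub \cite{FS}.

Section 1 recalls the facts on $UV^1$-maps that we need. In Section 2 we turn condition (L) into a decomposition of the exterior of a circle $Y\subset M$. In Section 3 we use it to construct admissible maps, all of whose orbits converge to $Y$. In Section 4 we show that an admissible map can be made reversible along prescribed arcs, and in Section 5 we find suitable arcs. In Section 6 we move $Y$ along them and prove the main theorem.

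\section{Preliminaries. Maps with simply connected fibres}

Throughout, $M$ is a closed $2$-connected smooth manifold of dimension $n\geq10$, and $f:M\to M$ is a map of degree $d$. Maps are continuous. Manifolds are smooth and may have boundary or corners. We write $S^1=\R/\Z$ and fix an irrational $\omega\in S^1$. An $\eps$-homotopy is a homotopy whose tracks have diameter less than $\eps$.

\begin{defn}
A map $g:V\to W$ of compact connected manifolds is $UV^1(\eps)$ if the following holds. Let $(K,K_0)$ be a finite polyhedral pair with $\dim K\leq2$, and let $a:K\to W$ and $a_0:K_0\to V$ satisfy $ga_0=a|_{K_0}$. Then $a_0$ extends to $\tilde a:K\to V$ with $g\tilde a$ $\eps$-homotopic to $a$ rel $K_0$. If this holds for all $\eps>0$, then $g$ is a \emph{$UV^1$-map}.
\end{defn}

A map is $UV^1$ if and only if each fibre is nonempty and connected, and each neighbourhood of the fibre contains a smaller one whose loops contract in the first. This property of a fibre depends only on its homeomorphism type, see \cite{La}. It is therefore preserved by composing with homeomorphisms, taking products with the identity, and restricting to full preimages. A map $\eps$-homotopic to a $UV^1$-map is $UV^1(5\eps)$, by the homotopy extension property.

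Call a compact set $Z\subset V$ \emph{negligible} (or $LCC^1$) if every map of a finite $2$-complex into $V$ can be approximated by maps missing $Z$. By transversality, this is so if $Z$ is covered by $\partial V$ and finitely many immersed submanifolds of codimension at least three.

\begin{thm}[Bestvina--Walsh, Bryant--Ferry--Mio \cite{BFM}]\label{BW}
There is a universal constant $c$ with the following property. Let $V$, $W$ be compact connected manifolds, with $\dim V\geq5$ and with any compatible metric on $W$, and let $Z\subset V$ be negligible. Then every $UV^1(\eps)$-map $V\to W$ is $c\eps$-homotopic rel $Z$ to a $UV^1$-map.
\end{thm}

Taking $\eps>\operatorname{diam}W$ we obtain

\begin{corl}\label{BW2}
If moreover $V$ is simply connected and $W$ is $2$-connected, then every map $V\to W$ is homotopic rel $Z$ to a $UV^1$-map.
\end{corl}

Since $n-5\geq5$, there is a $UV^1$-map $\mu:S^{n-5}\to S^{n-5}$ of degree $d$. For $l\geq n-4$ we define the \emph{model map} of $\R^l=\R^{l-n+4}\times\R^{n-4}$ by
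$$m_l(x,v)=\big(x,\ |v|\,\mu(v/|v|)\big),\qquad m_l(x,0)=(x,0).$$
It preserves each orbit of $O(n-4)$, has $UV^1$ fibres, and has degree $d$ on spheres about the origin.

\section{A decomposition adapted to the map}

In this section we use (L) to pair the handles of $M$ into round handles, and then we move these onto a single circle. \emph{Until Theorem \ref{main} we assume that $f$ satisfies} (L). A map \emph{preserves} a filtration if it sends each term into itself. When handles are moved by isotopies, or collars are inserted, we transport such maps without comment.

\subsection{Cancellation of eigenvalues}

Identify a closed ball $D\subset M$ with the ball of radius $2$ in $\R^4\times\R^{n-4}$. The complement $M\setminus\Int D$ has the homotopy type of a complex of dimension less than $n$, and $\pi_n(M,M\setminus\Int D)=\Z$. After a homotopy we may therefore assume that $f$ preserves $M\setminus\Int D$ and equals $m_n$ on $D$.

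Let $M_+\cong S^3\times D^{n-3}$ be the closed $\frac12$-neighbourhood of the unit sphere of $\R^4$, and let $M_-=M\setminus\Int M_+$. Both are preserved by $f$, and $M_-$ is $2$-connected. Let $V_0$ be a copy of $M_+$ lying in a ball in the interior of $M_-$. After a homotopy in the interior of $M_-$ we may assume that $f=\id$ on $V_0$.

The Lefschetz numbers of $f^k$ on $V_0$ and on $(M,M_-)$ are $\chi(S^3)$ and $\pm d^k\chi(S^3)$, so both vanish. Hence those on $(M_-,V_0)$ vanish too. The cobordism $M_-\setminus\Int V_0$ is $2$-connected relative to each of its ends, and the ends are simply connected. By \cite{Sm}, $M_-$ is obtained from $V_0$ by attaching handles of indices $3,\dots,n-3$.

\begin{lem}\label{pairing}
There are a filtration $V_0\subset V_1\subset\dots\subset V_p=M_-$ and a map $G:M_-\to M_-$ preserving it, homotopic to $f|_{M_-}$ and equal to the identity on $V_0$, such that each step is of one of two types.
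\begin{description}
\item[i)] $V_j$ arises from $V_{j-1}$ by attaching a handle of index $3$ or $4$, and $G(V_j)\subset V_{j-1}$.
\item[ii)] $V_j$ arises by attaching disjointly to $\partial V_{j-1}$ equally many handles of indices $k$ and $k+1$. Their classes $x_a\in\pi_k(V_j,V_{j-1})$ and $y_a\in\pi_{k+1}(V_j,V_{j-1})$ satisfy
$$G_*x_a=\sum_be_{ab}x_b,\qquad G_*y_a=\sum_be_{ab}y_b$$
with the same integer matrix $(e_{ab})$.
\end{description}
The last step is of type \emph{ii)} with $k=n-4$. In the other steps of this type $3\leq k\leq n-5$.
\end{lem}

\begin{proof}
By a \emph{lattice} we mean a finitely generated free abelian group with an endomorphism. Start with a map $G$ preserving the filtration by index. The handles of index $k$ form a \emph{block} of degree $k$, with lattice $\Lambda_k$ given by the chain map.

Given a lattice $\Lambda$, we can \emph{insert $\Lambda$ in degrees $k,k+1$}. This means taking the boundary connected sum at $V_0$ with an $n$-ball built from $\operatorname{rank}\Lambda$ cancelling pairs of handles of these indices. Homotopically we wedge on a bouquet of $(k+1)$-discs. We extend $G$ by the reduced cone on a self-map of the bouquet of $k$-spheres which realizes $\Lambda$. This creates two blocks with lattice $\Lambda$, and changes neither $M_-$ nor the homotopy class of $G$.

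First insert $\Lambda_{n-3}$ in degrees $n-5,n-4$. Reserve the upper new block and the original block of degree $n-3$ for the last step. The remaining blocks have degrees in $[3,n-4]$. Let $x$ be the alternating sum of their lattices in the free abelian group on the isomorphism classes of lattices. The alternating sums of traces of all positive powers vanish, so the alternating product of the polynomials $\det(1-z\Lambda)$ is $1$.

By Almkvist's theorem \cite{Al}, a class in the Grothendieck group of lattices is determined by its rank and by $\det(1-z\Lambda)$. Hence
$$x=e\langle O\rangle+\sum\pm\big(\langle\Lambda\rangle-\langle\Lambda'\rangle-\langle\Lambda/\Lambda'\rangle\big),$$
where $e\in\Z$, $O=(\Z,0)$, and each $\Lambda'\subset\Lambda$ is an invariant subgroup with free quotient.

For each term of the sum insert $\Lambda$ in degrees $3,4$, using a basis adapted to $\Lambda'$. Regard one of the two new blocks as a block $\Lambda'$ followed by a block $\Lambda/\Lambda'$, choosing which one so that the term is cancelled. Insert also $|e|$ copies of $O$ in degrees $3,4$, with $G$ constant on them. In each copy set aside one handle for a step of type i), choosing its parity so that $e\langle O\rangle$ is cancelled. Now $x=0$. Thus the blocks not reserved or set aside split into pairs with isomorphic lattices and degrees of opposite parity.

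Order the unreserved blocks by degree, with each $\Lambda'$ before its quotient. Every initial segment is a subhandlebody preserved by $G$. Consider a pair with lattice $\Lambda$ and degrees $k<k'$. We denote its blocks by $[k]$ and $[k']$, and new blocks by their degrees.
\begin{itemize}
\item If $k'\geq k+3$, insert $\Lambda$ in degrees $(k+1,k+2),\dots,(k'-2,k'-1)$ and form the steps $([k],k+1),\ (k+2,k+3),\ \dots,\ (k'-1,[k'])$.
\item If $k'=k+1\leq n-5$, insert $\Lambda$ in degrees $k+1,k+2$ and form the steps $([k],k+1)$ and $([k+1],k+2)$.
\item If $k'=k+1=n-4$, insert $\Lambda$ in degrees $k-1,k$ and form the steps $(k-1,[k])$ and $(k,[k+1])$.
\end{itemize}
A step containing an old block takes the place of that block in the order. Steps consisting of two new blocks come immediately after the step containing $[k]$. Every inserted lower block then precedes its upper block, so $G$ preserves the resulting filtration. The two blocks of a step lie in different boundary connected summands. Hence they are attached disjointly, and $G$ acts on each of them separately by the matrix of $\Lambda$.
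\end{proof}

\subsection{Round handles}

A \emph{round $k$-handle} is $S^1\times D^k\times D^{n-1-k}$, attached along $S^1\times S^{k-1}\times D^{n-1-k}$. Write $\LL$ for the free loop space. Each $V_j$ is $2$-connected, so $\LL V_j$ is simply connected, and there is a natural splitting
\begin{equation}\label{split}
\pi_k(\LL V_j,\LL V_{j-1})=\pi_k(V_j,V_{j-1})\oplus\pi_{k+1}(V_j,V_{j-1}).
\end{equation}
The core $S^1\times D^k$ of a round handle defines an element of this group.

\begin{lem}\label{round}
In a step of type \emph{ii)}, $V_j$ arises from $V_{j-1}$ by attaching disjoint round $k$-handles whose cores represent the classes $(x_a,y_a)$.
\end{lem}

\begin{proof}
By Asimov's fundamental lemma \cite{As}, a $k$-handle and a $(k+1)$-handle attached disjointly to a connected boundary can be replaced by one round $k$-handle. Its attaching torus is the connected sum of the attaching $k$-sphere with a thin torus $S^1\times S^{k-1}$ about the attaching $(k-1)$-sphere. So the replacement can be made for each $a$ separately and disjointly.

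Let $V$ be $V_{j-1}$ with the $a$-th pair attached. By homotopy excision,
$$\pi_k(V,V_{j-1})=\Z,\qquad \pi_{k+1}(V,V_{j-1})=\pi_{k+1}(S^k\vee S^{k+1})=\Z/2\oplus\Z .$$
The core carries the relative homology, so its class is $(\pm x_a,\pm y_a+z)$ with $z\in\Z/2$. Reflections of $D^k$ and $S^1$ correct the signs. Reparametrizing $S^1\times D^k$ by the nontrivial loop in $SO(k)$ changes $z$ by the Hopf class, so we can make $z=0$.
\end{proof}

\subsection{The exterior of a circle}

A \emph{mark} on a compact $n$-manifold $V$ is a codimension zero submanifold $S^1\times E\subset\partial V$, with a collar $S^1\times E\times[0,1]$. A \emph{half-handle of index $a$} is
$$S^1\times D^a\times D^b\times[0,1],\qquad a+b=n-2.$$
It is glued to the side of the collar along $S^1\times\partial D^a\times D^b\times[0,1]$, respecting the first and last factors. Its face $S^1\times D^a\times D^b\times\{0\}$ is added to the mark, so that $E$ acquires an $a$-handle. If there is no further gluing, the half-handle is \emph{absorbing}. If its opposite face is also glued to the unmarked part of $\partial V$, it is \emph{emitting}. These are round versions of the two kinds of half-handles in \cite{BNR}. Turning a decomposition upside down interchanges the two kinds and replaces $a$ by $n-2-a$.

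\begin{lem}\label{half}
Suppose that $V=V_{j-1}$ is marked with $E$ a disc, and that $V'=V_j$ is as in Lemma \ref{round}. Then $V'$ is obtained by attaching emitting half-handles of index $k-1$, which gives $(V^+,E^+)$, and then absorbing half-handles of index $k$, which gives $(V',E')$. Here $E'$ is a disc, $V\subset V^+$ is a homotopy equivalence,
$$(E',E^+,E)\simeq\Big(\bigvee_aD^k,\ \bigvee_aS^{k-1},\ *\Big),$$
and the $a$-th copy of $S^1\times D^k$ in the mark represents $(x_a,y_a)$.
\end{lem}

\begin{proof}
Put $b=n-1-k\geq3$. The manifold $\partial V$ is simply connected. So the circles $S^1\times\{\mathrm{pt}\}$ in the attaching regions can be isotoped to circles $S^1\times\{\mathrm{pt}\}$ at the edge of the mark. Their framings can be matched by twisting the factors $D^b$, which does not affect the cores.

The mark, together with these circles, can be shrunk towards $S^1\times(\text{a tree})$. Since $k+2<n-1$, general position keeps the rest of the attaching tori away from it. We may thus assume that each attaching region meets the mark exactly in $S^1\times D_-^{k-1}\times D^b$, compatibly with the product structures, where $D^{k-1}_-$ is a hemisphere of $S^{k-1}$ lying in $E$ as a standard proper disc.

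Attach an emitting half-handle along the other half $S^1\times D_+^{k-1}\times D^b$ of each attaching region. This does not change the diffeomorphism type of $V$. It enlarges $E$ to a boundary connected sum $E^+$ of copies of $S^{k-1}\times D^b$, whose products with $S^1$ are the attaching regions.

Now attach absorbing half-handles along the parallel copies $S^{k-1}\times D^{b-1}\subset\partial E^+$. Apart from the mark, these are the given round handles, attached along isotopic embeddings. The new $k$-handles of $E'$ cancel the $(k-1)$-handles of $E^+$, and their products with $S^1$ are parallel to the cores.
\end{proof}

The same picture, without the factor $S^1$ and with $k=2$, $b=1$, decomposes $S^2\times D^1$ into three half-handles, the mark being a disc in the boundary. Multiply it by $D^{n-4}$ and pull it back by the Hopf map $S^3\to S^2$. We obtain an $O(n-4)$-invariant mark $S^1\times D^{n-2}$ on $S^3\times D^{n-3}$, and an invariant decomposition into half-handles of indices $0,1,2$, which are absorbing, emitting and absorbing respectively. We give this structure to both $V_0$ and $M_+$.

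Starting from $V_0$, Lemma \ref{half} gives a mark $S^1\times D^{n-2}$ on $M_-$. In steps of type i) the handle is attached away from the mark. Framed circles in the simply connected manifold $\partial M_-=\partial M_+$ are classified by their type with respect to the spin structure of $M$. The marks of $M_-$ and $M_+$ have the same type, because they come from two copies of one simply connected marked manifold. After an isotopy, and possibly a reflection of the disc, we may assume that they coincide.

Let $N$ be $M$ cut open along this common mark. Thus $N=M_-\cup_\Pi M_+$, where $\Pi$ is the closure of the unmarked part of $\partial M_+$. We have
$$\partial N=S^1\times\Sigma,\qquad \Sigma=E_-\cup E_+=S^{n-2},$$
where $E_\pm$ are the two copies of the disc. After rounding corners, $N$ is the exterior of a circle $Y\subset M$. We use collar coordinates $(\theta,w,t)\in S^1\times\Sigma\times[0,1]$. The blow-down $q:N\to M$ is a diffeomorphism from $N^\circ=N\setminus\partial N$ onto $M\setminus Y$, and near $Y$ it is $(\theta,w,t)\mapsto(\theta,tw)\in S^1\times\R^{n-1}$. A self-map $g$ of $N$ which preserves $\partial N$ and covers a rotation of $S^1$ there induces a self-map $\bar g$ of $M$.

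Adding the decomposition of $M_+$ upside down, we get a filtration
$$\emptyset=N_{-1}\subset N_0\subset\dots\subset N_{r-3}=M_-\subset\dots\subset N_r=N.$$
We insert collars so that $N_{i-1}\subset\Int N_i$, interiors being taken relative to $N$. Near $\partial N$ we have $N_i=S^1\times E_i\times[0,1]$. The \emph{layer} $S_i=N_i\setminus\Int N_{i-1}$ is called absorbing, emitting or ordinary according to the handles it contains. We record the indices.
\begin{itemize}
\item $S_0$ is absorbing of index $0$. The other absorbing layers have index at least $2$.
\item $S_r$ is emitting of index $n-2$. The other emitting layers have index at most $n-4$.
\item All half-handles in $N_{r-4}$ have index at most $n-5$.
\end{itemize}

\begin{prop}\label{filtered}
There is a map $F:N\to N$ such that $F(N_i)\subset N_i$ for all $i$, $F(N_i)\subset N_{i-1}$ for ordinary layers, $F=f$ on $M_+$, $F(\theta,w)=(\theta,\psi(w))$ on $\partial N$ for some $\psi:\Sigma\to\Sigma$, and $\bar F\simeq f$.
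\end{prop}

\begin{proof}
We deform $G$ step by step so that it preserves the finer filtration and has the form $\id\times\psi$ on the mark. On $V_0$, and in steps of type i), nothing needs to be done.

Consider a step $V\subset V^+\subset V'$ as in Lemma \ref{half}, with $G$ already in the required form on $V$. As $V^+$ deformation retracts to $V$, we may assume $G(V^+)\subset V^+$. Extend $\psi|_E$ to a self-map $\psi$ of $(E',E^+)$ which acts on $\pi_k(E',E^+)$ by the matrix $(e_{ab})$. Both $G|_{S^1\times E'}$ and $\id\times\psi$ define maps
$$(E',E^+)\to(\LL V',\LL V^+).$$
They agree on $E$. By \eqref{split} and Lemmas \ref{pairing} and \ref{half}, both send the $a$-th disc to the class $\sum_be_{ab}(x_b,y_b)$. So they are homotopic rel $E$ as maps of pairs. Extend this homotopy, rel $V$, successively over $V^+$, $V'$ and the later terms of the filtration, each time within the term concerned. This completes the induction.

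Let $G_s$, $0\leq s\leq1$, be a homotopy in $M_-$ from the resulting map to $f|_{M_-}$. Both ends have product form on $S^1\times E_-$. Since $\LL M_-$ is simply connected and $E_-$ is a disc, we may assume that on $S^1\times E_-$ the homotopy is the product of $\id_{S^1}$ with the linear homotopy in $E_-$.

Take $\varphi:M_-\to[0,1]$ equal to $0$ on $N_{r-4}$, equal to $1$ on $\Pi$, and independent of $\theta$ on the mark. Put $F(x)=G_{\varphi(x)}(x)$ on $M_-$ and $F=f$ on $M_+$. Replacing $\varphi$ by $\max(\varphi,s)$ deforms $F$ to the cut-open map $f$, through maps of product form on $\partial N$. Hence $\bar F\simeq f$.
\end{proof}

\section{Admissible maps}

We now compose $F$ with a gradient flow to get a map all of whose orbits converge to $Y$. At the same time we make its fibres $UV^1$.

\subsection{The flow}

The decomposition of $N$ corresponds in the usual way to a Morse--Bott function $h$ having the $N_i$ as sublevel sets and independent of $\theta$ on $\partial N$. Its critical set $C_i$ in $S_i$ is an interior point if the layer is ordinary. Otherwise $C_i$ consists of the central circles of the half-handles, near which
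$$h=\mathrm{const}-|x|^2+|y|^2\pm t^2,\qquad (x,y)\in D^a\times D^b,$$
with the plus sign in the absorbing case.

Let $\xi$ be a descending gradient-like field on $\Sigma$ for $h|_{\partial N}$, equal to $x\partial_x-y\partial_y$ near the critical points. Denote its flow by $\xi_T$. Let $\alpha(w)$ be a sum of bump functions supported in these charts, equal to $-1$ near the absorbing and to $+1$ near the emitting critical points. Off the critical set, the field
\begin{equation}\label{field}
X=\xi(w)+\alpha(w)\,t\,\partial_t
\end{equation}
decreases $h$ near $\partial N$. Extend it to a descending gradient-like field $X$ on $N$, with flow $\Phi_T$. After shrinking and rescaling the collar, \eqref{field} holds for $t\leq1$. Extend $t$ to a smooth function on $N$ which exceeds $1$ off the collar. Note that $X\log t$ is bounded on $N^\circ$, and that within the collar $t$ is nonincreasing along the flow in absorbing layers and nondecreasing in emitting ones.

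Let $P_i$ be the union of the unstable manifolds of $C_0,\dots,C_i$, and let $Q_i$ be the union of the stable manifolds of $C_i,\dots,C_r$. These sets are compact, $P_i\subset N_i$, and $Q_{i+1}\cap N_i=\emptyset$. We use three standard properties of such flows. The sets $\Phi_T(N_i)$ shrink to $P_i$. A compact set missing $Q_{i+1}$ is eventually carried into $\Int N_i$. The time an orbit spends in $S_i$ outside a given neighbourhood of $C_i$ is uniformly bounded.

\subsection{Definition and existence}

\begin{defn}
Let $0<\kappa<1$ and $x,y\in N^\circ$. We say that $y$ is a \emph{$\kappa$-successor} of $x$ if for every $i$:
\begin{description}
\item[S1)] $x\in N_i$ implies $y\in\Int N_i$, and even $y\in\Int N_{i-1}$ if $S_i$ is ordinary;
\item[S2)] if $x,y\in S_i$, then $t(y)\leq\kappa\, t(x)$ if $S_i$ is absorbing, and $t(x)\leq\kappa\, t(y)$ if $S_i$ is emitting.
\end{description}
\end{defn}

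If $y$ is a $\kappa$-successor of $x$, then so is any point reached from $y$ by flowing forward within the collar. This follows from the monotonicity of $t$ noted above.

\begin{defn}
A map $g:N\to N$ is \emph{admissible} if
\begin{description}
\item[A1)] $g^{-1}(\partial N)=\partial N$, and $g(\theta,w,t)=(\theta+\omega,\psi(w),\lambda(w)t)$ near $\partial N$, for a map $\psi:\Sigma\to\Sigma$ and a continuous function $\lambda>0$;
\item[A2)] $g$ and $\psi$ are $UV^1$-maps, and $\bar g\simeq f$;
\item[A3)] for some $\kappa<1$, $g(x)$ is a $\kappa$-successor of $x$ for all $x\in N^\circ$.
\end{description}
\end{defn}

The map $\psi$ then has degree $d$. By A1), condition S1) with $y=g(x)$ holds on $\partial N$ as well.

\begin{prop}\label{exist}
Admissible maps exist.
\end{prop}

\begin{proof}
Take $F$ and $\psi$ from Proposition \ref{filtered}, and put $P=P_{r-4}$. We have $P\cap\partial N=S^1\times P'$, where $P'$ is a union of cells of dimension at most $n-5$. The set $P\cap N^\circ$ is covered by the unstable manifolds of emitting circles, of dimension at most $n-3$, and those of ordinary critical points. Hence $\partial E_-\cup P'$ is negligible in $E_-$, and $\partial M_-\cup P$ is negligible in $M_-$.

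By Corollary \ref{BW2}, deform $\psi:E_-\to E_-$ rel $\partial E_-\cup P'$ to a $UV^1$-map. Extend this to a homotopy of $F:M_-\to M_-$ rel $\Pi\cup P$. Then deform $F:M_-\to M_-$ rel $\partial M_-\cup P$ to a $UV^1$-map.

On $M_+$ the map $F$ is still the model map. So every fibre of $F$ is a fibre either of $F|_{M_-}$ or of the model map, and $F$ is $UV^1$. The same is true of $\psi$. Moreover
\begin{equation}\label{miss}
F(P_i)\cap Q_{i+1}=\emptyset\ \text{ for } i<r,\qquad F(P_i)\cap Q_i=\emptyset\ \text{ for ordinary layers}.
\end{equation}
Indeed, $F$ is unchanged on $P$, and it still preserves $N_i$ for $i\geq r-3$.

Identify $N$ with $\{t\geq\tau\}$ by a small reparametrization of $t$. Transport $F$ to this set and extend it by $(\theta,\psi(w),t)$ for $t\leq\tau$. The new map, again denoted by $F$, is $UV^1$ and satisfies $F^{-1}(\partial N)=\partial N$. For small $\tau$ it retains the open conditions \eqref{miss}. The function $\log t(Fx)-\log t(x)$ is bounded on $N^\circ$.

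Let $\Theta(\theta,w,t)=(\theta+b(t),w,t)$, where $b=\omega$ near $0$ and $b=0$ near $1$, extended by the identity. Put
$$g=\Theta\,\Phi_T\,F\,\Phi_T .$$
Conditions A1) and A2) are clear, and $\Theta$ preserves $t$ and all layers. By \eqref{miss} there is $T_0$ such that $\Phi_{T_0}F\Phi_{T_0}$ maps $N_i$ into $\Int N_i$, and into $\Int N_{i-1}$ for ordinary layers. This gives S1) for $T\geq T_0$.

Suppose that $x,g(x)\in S_i$. By the choice of $T_0$, the flow line of $x$ stays in $S_i$ during $[0,T-T_0]$, and that of $F\Phi_T(x)$ stays in $S_i$ during $[T_0,T]$. Both spend all but a bounded part of this time near $C_i$, where $X\log t=\mp1$. So $\log t(gx)-\log t(x)$ differs by a bounded amount from $-2T$ in the absorbing case, and from $2T$ in the emitting case. For large $T$ this gives S2).
\end{proof}

\begin{prop}\label{converge}
If $g$ is admissible, then every orbit of $\bar g$ converges to $Y$ and accumulates at every point of $Y$. The map $\bar g$ is uniquely ergodic and has zero entropy.
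\end{prop}

\begin{proof}
By S1) an orbit in $N^\circ$ eventually stays in one layer, which is not ordinary. Since $t$ is bounded, S2) shows that this layer is absorbing and that $t\to0$. On $Y$ the map is an irrational rotation. The remaining assertions follow, the last one from the variational principle.
\end{proof}

Fix a complete Riemannian metric $\rho$ on $N^\circ$ which equals $d\theta^2+dw^2+(dt/t)^2$ in the collar. Its end is cylindrical. The maps $q$ and $\log t$, and every map satisfying A1), are uniformly continuous for $\rho$.

\begin{lem}\label{margin}
If $g$ is admissible, there are $\eta_g>0$ and $\kappa<1$ such that $y$ is a $\kappa$-successor of $x$ whenever $\rho(g(x),y)<\eta_g$.
\end{lem}

\begin{proof}
Condition S1) is stable because the $N_i$ are compact. The function $t(gx)/t(x)$ extends continuously to $N$. On the compact set $S_i\cap g^{-1}(S_i)$ it is less than $1$ in the absorbing case and greater than $1$ in the emitting case. The same holds, with a uniform gap, for all $x\in S_i$ with $g(x)$ near $S_i$. Now use the uniform continuity of $\log t$.
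\end{proof}

\section{Reversibility along arcs}

The aim of this section is to perturb an admissible map so that each point of certain prescribed arcs has exactly one preimage.

\subsection{Removing superfluous preimages}

\begin{lem}\label{isolate}
\emph{a)} Let $\psi:\Sigma\to\Sigma$ be a $UV^1$-map of degree $d$, and let $w_j$ be finitely many points with distinct images $w_j'$. Then $\psi$ can be approximated by $UV^1$-maps $\psi'$ such that $\psi'^{-1}(w_j')=\{w_j\}$ and $\psi'=m_{n-2}$ in smooth charts centred at $w_j$ and $w'_j$.

\emph{b)} Let $g:V\to W$ be a $UV^1$-map of compact connected $n$-manifolds with $g(\partial V)\subset\partial W$. Let $A_j:[0,1]\to V$ and $B_j=gA_j$ be two finite families of disjoint smooth arcs, which meet the boundary transversally and exactly at their initial points. Suppose that $A_j(0)$ is the only preimage of $B_j(0)$ in $\partial V$, and that $g|_{\partial V}=m_{n-1}$ in smooth charts centred at these points. Then $g$ can be approximated, rel $\partial V$, by $UV^1$-maps $g'$ such that
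$$g'^{-1}(B_j(s))=\{A_j(s)\},\qquad s\in[0,1].$$
\end{lem}

\begin{proof}
We prove b). All arcs are treated simultaneously, and we omit the index $j$. Extend the boundary charts along the arcs to coordinates $(s,z)$, with $s\geq0$ and $z\in\R^{n-1}$, in which $A(s)$ and $B(s)$ are $(s,0)$. Let $\Omega(u)$ denote the closed $u$-neighbourhood of $[0,1]\times\{0\}$ in either chart. The model $(s,z)\mapsto(s,m_{n-1}(z))$ preserves the distance to this segment.

Fix a small $\eps>0$. Choose $u_1<\eps$ so that $g(s,z)$ is $\eps/2$-close to $(s,0)$ on $\Omega(u_1)$, and $g$ is the model on $\Omega(u_1)\cap\partial V$.

\emph{Step 1: moving all preimages into $\Omega(u_1)$.} By an arbitrarily small change rel $\partial V$ we obtain a map $g_1$ which is the model near $A$, maps interior to interior, and is transverse to $B$ away from $A$. Then $g_1^{-1}(B)=A\sqcup K$, where $K$ is a compact $1$-manifold in the interior of $V$.

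For $x\in K$ write $g_1(x)=B(s(x))$. The maps $x\mapsto x$ and $x\mapsto A(s(x))$ have nearly equal compositions with $g$. Since $g$ is $UV^1$, they are joined by a homotopy whose tracks have small images under $g$. By general position we may replace this homotopy by an embedding of $K\times[0,1]$ in the interior of $V$, missing $A$ and ending in the interior of $\Omega(u_1)$.

Sliding along this product, within a thin neighbourhood of it, gives a homeomorphism $\beta$ which carries $K$ into the interior of $\Omega(u_1)$ and moves each point only near one track. So $g_2=g_1\beta^{-1}$ is as close to $g$ as we wish. It equals the model on some $\Omega(u_0)$ with $u_0<u_1$, and $g_2^{-1}(B)\subset\Int\Omega(u_1)$.

\emph{Step 2: clearing the shell.} On $\Omega(u_1)$ write $g_2=(v,\zeta)$, where $|v-s|<\eps$ and $|\zeta|<\eps$. The image of the boundary of the shell $\Omega(u_1)\setminus\Int\Omega(u_0)$ misses $B$. The part of the shell with $s\leq1-2\eps$ is
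$$S^{n-2}\times[u_0,u_1]\times[0,1-2\eps].$$
It retracts onto the union of its inner, outer and bottom faces. On these faces $\zeta\neq0$, because $v<1$. Compose $\zeta$ with this retraction, so that the image of this part misses $B$.

The boundary of the remaining part of the shell now maps into the $10\eps$-ball about $(1,0)$ with $B$ removed. This is a ball with one radius removed, which is contractible, so the map extends into it. We get a map $g_3$ which differs from $g$ by $O(\eps)$, equals the model on $\Omega(u_0)$, and satisfies $g_3^{-1}(B)=A$.

\emph{Step 3: restoring the $UV^1$ property.} For small $u$, the map $g_3$ sends $V\setminus\Int\Omega(u)$ into $W\setminus\Int\Omega(u)$. This restriction is $UV^1(\eps')$, where $\eps'\to0$ as $\eps\to0$, provided $u$ is small enough. Indeed, solve a given lifting problem in $V$ and $W$. The solution is a map of a $2$-complex, and the accompanying homotopy is a map of a $3$-complex. By general position they can be moved off $A$ and $B$, and then radially out of $\Int\Omega(u)$.

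Apply Theorem \ref{BW} to the restriction, rel its whole boundary, and extend the result by the model over $\Omega(u)$. The fibres over $\Int\Omega(u)$ are those of the model. All other fibres are those of the new restriction. This proves b).

The proof of a) is the same, with oriented charts, balls $\Omega(u)$ and a finite set $K$. In Step 2 the outer sphere of the shell maps to a small punctured ball with degree $d$, because it encloses all preimages. The inner sphere does so too. Hence the map extends over the shell into the punctured ball.
\end{proof}

\subsection{Realizing approximate images}

A path $\gamma:[0,1]\to N$ is \emph{radial} if $\gamma(s)\in N^\circ$ for $s>0$ and $\gamma(s)=(\theta,w,bs)$ for small $s$, with $\theta$, $w$ and $b>0$ constant. We call $(\theta,w)$ its \emph{foot}. For paths and maps, $\rho$ denotes the uniform distance over $(0,1]$ and $N^\circ$ respectively.

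\begin{prop}\label{realize}
Let $g$ be admissible and $0<\eta<\eta_g$. There is $\eta'>0$ with the following property. Let $A_j$ and $B_j$ be two finite families of disjoint smooth radial arcs, with feet $(\theta_j,w_j)$ and $(\theta_j+\omega,w_j')$, where the $w_j$ are distinct and the $w'_j$ are distinct. If $\rho(gA_j,B_j)<\eta'$ for all $j$, then there is an admissible $g'$ with $\rho(g,g')<\eta$ and
$$g'^{-1}(B_j(s))=\{A_j(s)\},\qquad s\in[0,1].$$
\end{prop}

\begin{proof}
The constants in $O(\eta')$ below do not depend on the arcs. Let $\psi$ and $\lambda$ be as in A1). An $O(\eta')$-homotopy of $\psi$ makes it send $w_j$ to $w'_j$. Apply Theorem \ref{BW} rel $\{w_j\}$ and then Lemma \ref{isolate} a). We obtain a $UV^1$-map $\psi'$, within $O(\eta')$ of $\psi$, which is the model near each $w_j$ and has no other preimage of $w_j'$. Choose a smooth $\lambda'>0$ with $|\log(\lambda'/\lambda)|<2\eta'$ such that the map
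\begin{equation}\label{collarmap}
(\theta,w,t)\mapsto(\theta+\omega,\psi'(w),\lambda'(w)t)
\end{equation}
sends $A_j(s)$ to $B_j(s)$ for small $s$.

Take $\tau$ so small that the following takes place where $g$ has the form in A1) and the arcs consist only of their radial parts. Put $W=\{t\geq\tau\}$, and let $V$ be $N$ with the collar $\{\lambda'(w)t<\tau\}$ removed. A reparametrization of $t$, changing $\log t$ by at most $2\eta'$, gives a homeomorphism $\beta:V\to g^{-1}(W)$. The map $g\beta:V\to W$ is $UV^1$ and is within $O(\eta')$ of $g$.

On the negligible set $Z=\partial V\cup\bigcup_j(A_j\cap V)$ prescribe values by \eqref{collarmap} and by $A_j(s)\mapsto B_j(s)$. These values are $O(\eta')$-homotopic in $W$ to those of $g\beta$, along short geodesics. The estimate is independent of $\tau$, as the end is cylindrical. Extend the homotopy over $V$ with the same bound. Then apply Theorem \ref{BW} rel $Z$, with the metric $\rho$, and finally Lemma \ref{isolate} b).

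Extend the resulting map $V\to W$ to $N$ by \eqref{collarmap}. This gives $g'$ with the required preimages and with $\rho(g,g')=O(\eta')$. Its fibres over $\{t<\tau\}$ are homeomorphic to fibres of $\psi'$, and its other fibres lie in $V$, so it is $UV^1$. For small $\eta'$ we have $\bar g'\simeq\bar g$, and A3) holds by Lemma \ref{margin}.
\end{proof}

\section{Equicontinuous orbits of paths}

Here we join $Y$ to an arbitrary point by a path which has an equicontinuous approximate orbit in both directions of time.

Fix $0<\delta<1$ and a smooth function $\chi(t)\in[0,1]$ equal to $1$ for $t\leq\delta/2$ and to $0$ for $t\geq\delta$. A \emph{$\delta$-sweep} is a positive time map $\sigma$ of the field $\chi(t)X$. It is supported in $\{t\leq\delta\}$ and preserves $\theta$. Thus $\bar\sigma$ is close to the identity when $\delta$ is small, however long the time is. Both $\sigma$ and $\sigma^{-1}$ preserve radial paths and are uniformly continuous for $\rho$. If $g$ is admissible, so is $\sigma g$.

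\begin{prop}\label{paths}
Let $g$ be admissible, $u\in N^\circ$, $0<\eta<\eta_g$ and $0<\delta<1$. There are a $\delta$-sweep $\sigma$ and radial paths $\gamma_j$, $j\in\Z$, such that
\begin{description}
\item[i)] $\gamma_0(1)=u$, and the foot of $\gamma_j$ has $\theta=j\omega$;
\item[ii)] $\rho(g\gamma_j,\sigma^{-1}\gamma_{j+1})\leq\eta$ for all $j$;
\item[iii)] the family $q\gamma_j:[0,1]\to M$, $j\in\Z$, is equicontinuous.
\end{description}
\end{prop}

\begin{proof}
By Lemma \ref{margin}, condition ii) implies that both $\sigma^{-1}\gamma_{j+1}(s)$ and $\gamma_{j+1}(s)$ are $\kappa$-successors of $\gamma_j(s)$ for $s>0$. We use this throughout.

\emph{Choice of $\sigma$.} Take $\eta_1<\eta/2$ such that $\rho(x,x')\leq\eta_1$ implies $\rho(gx,gx')<\eta/2$. Let $\Gamma\subset\Sigma$ be the $1$-skeleton of a triangulation so fine that every point is $\eta_1$-close to a vertex and every path is $\eta_1$-close to a path in $\Gamma$.

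The $\xi$-stable manifolds of the absorbing critical points other than the minimum have codimension at least two. So do the unstable manifolds of the emitting critical points other than the maximum. By general position we may assume that $\Gamma$ misses all of them, and that its vertices lie on flow lines from the maximum to the minimum. By compactness there is $T$ such that
\begin{itemize}
\item[a)] $\xi_T(\Gamma\cap E_i)\subset\Int E_{i-1}$ if $S_i$ is absorbing and $i>0$;
\item[b)] $\xi_{-T}(\Gamma\setminus\Int E_{i-1})\cap E_i=\emptyset$ if $S_i$ is emitting and $i<r$;
\item[c)] $\xi_T(v)\in\Int E_0$ and $\xi_{-T}(v)\notin E_{r-1}$ for every vertex $v$.
\end{itemize}
Let $\sigma$ be the $\delta$-sweep of time $T$. Let $\gamma_0$ be a radial path ending at $u$, with foot $(0,v)$ for a vertex $v$.

Given $s_0>0$, to \emph{adjust} a radial path will mean to change its $w$-coordinate by at most $\eta_1$, inside the collar and away from $s=0$, so that $w\in\Gamma$ whenever $s\geq s_0$ and $t\leq\delta/2$. This does not alter $t$.

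\emph{Positive times.} Change the $w$-coordinate of $g\gamma_0$ near $s=0$ by at most $\eta_1$, so that its foot lies at a vertex. Apply $\sigma$ to get $\gamma_1$. By c), $\gamma_1[0,s_0]\subset N_0$ for some $s_0>0$, and this will persist for all later paths. From now on we put $\gamma_{j+1}=\sigma g\gamma_j$, with finitely many exceptions described next.

Suppose that $\gamma_j$ lies in $N_i$, with $i>0$. We arrange that some later path lies in $N_{i-1}$. For an ordinary layer this happens at once. For an emitting layer it happens after finitely many steps by S2), since $t$ is bounded above on $N$ and bounded away from zero on $\gamma_j[s_0,1]$.

For an absorbing layer, S2) shows that for large $l$ every $\kappa$-successor of $\gamma_l(s)$ which lies in $S_i$ has $t<\delta/2$. For one such $l$, adjust $g\gamma_l$ before applying $\sigma$. The points of the adjusted path lie in $N_i$, and those outside $N_{i-1}$ have $t<\delta/2$ and $w\in\Gamma$. As long as they remain in $S_i$, the sweep does not increase $t$, so $w$ follows the flow of $\xi$. By a), $\gamma_{l+1}$ lies in $N_{i-1}$.

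Eventually the paths lie in $N_0$, and then $t\circ\gamma_j\to0$ uniformly. By A1) we have $\theta\circ\gamma_{j+1}=\theta\circ\gamma_j+\omega$ for all large $j$.

\emph{Negative times.} Every radial path has radial lifts under $g$ with arbitrarily small $\rho$-error. Indeed, its initial part lifts exactly by A1), since $\psi$ is onto. The rest is compact in $N^\circ$ and lifts approximately, from the given starting point, since $g$ is $UV^1$. For $j<0$ let $\gamma_j$ be such a lift of $\sigma^{-1}\gamma_{j+1}$, with error less than $\min(\eta/2,2^j)$, again with finitely many exceptions. By c), after decreasing $s_0$ we have $\gamma_j[0,s_0]\cap N_{r-1}=\emptyset$ for all $j<0$.

Suppose that $\gamma_j$ misses $N_{i-1}$, with $j<0$ and $0\leq i<r$. We arrange that some earlier path misses $N_i$. If $\gamma_{j-l}(s)\in N_i$, then $s\geq s_0$, and the points $\gamma_{j-l}(s),\dots,\gamma_j(s)$ all lie in $S_i$. For an ordinary layer this is impossible when $l\geq1$. For an absorbing layer it gives $t(\gamma_j(s))\leq\kappa^l\max t$, which is impossible for large $l$.

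For an emitting layer it gives $t(\gamma_{j-l}(s))\leq\kappa^l\max t$, which is less than $\delta/2$ for large $l$. For one such $l$, adjust $\gamma_{j-l}$. By the choice of $\eta_1$, condition ii) survives, and hence so does the last estimate. The points of $\gamma_{j-l}$ in $N_i$ now have $t<\delta/2$ and $w\in\Gamma$. By b), $\sigma^{-1}\gamma_{j-l}$ misses $N_i$, and therefore so does $\gamma_{j-l-1}$.

Eventually the paths lie in $S_r$, and then $t\circ\gamma_j\to0$ uniformly as $j\to-\infty$. The errors $2^j$ are summable, so $\theta\circ\gamma_j-j\omega$ converges uniformly.

Thus in both directions of time the paths $q\gamma_j$ are uniformly asymptotic to rotated copies of a fixed path in $Y$. This proves iii).
\end{proof}

\section{Existence of minimal maps}

It remains to conjugate an admissible map so that its circle enters a given open set, while the map itself hardly changes.

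\subsection{Moving the circle}

Write $\operatorname{dist}$ for a metric on $M$ and for the associated uniform metric on $C(M,M)$.

\begin{lem}\label{drag}
Let $\phi:M\to M$ be a map and let $a_j:[0,1]\to M$, $|j|\leq J$, be disjoint smooth arcs such that
$$\phi^{-1}(a_{j+1}(s))=\{a_j(s)\},\qquad -J\leq j<J,\quad s\in[0,1].$$
Suppose that $\operatorname{dist}(a_j(s),a_j(s'))<\eps$ whenever $|s-s'|\leq1/J$. Then there is a homeomorphism $H$, isotopic to the identity, which sends $a_0(0)$ arbitrarily close to $a_0(1)$ and satisfies $\operatorname{dist}(H\phi H^{-1},\phi)<\eps$.
\end{lem}

\begin{proof}
Choose disjoint charts with coordinates $(s,z)\in\R\times\R^{n-1}$ in which $a_j(s)=(s,0)$. Let $\Delta_j$ be the distance to the arc in the $j$-th chart, truncated at a small constant so that it extends continuously to $M$. The functions $\Delta_j$ and $\Delta_{j+1}\circ\phi$ have the same zero set. Hence, given $l$ and a small $u_0$, we can choose $u_0>u_1>\dots>u_l>0$ such that wherever one of these two functions is at most $u_{i+1}$, the other is less than $u_i$.

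Let $\nu$ be a continuous nonincreasing function with $\nu(u_i)=i/(l+1)$, constant on $[0,u_l]$ and on $[u_0,\infty)$. Put $\nu_j=\nu\circ\Delta_j$. Then
\begin{equation}\label{slow}
|\nu_j(x)-\nu_{j+1}(\phi x)|\leq\frac2{l+1},\qquad x\in M,\quad -J\leq j<J.
\end{equation}

Put $s_j=1-|j|/J$. For $|j|<J$ define, in the $j$-th chart,
$$H(s,z)=\big(s+\nu_j(s,z)\,(s_j-s)_+,\ z\big),$$
and let $H$ be the identity elsewhere. For fixed $z$ and $s\leq s_j$, the function $\nu_j$ is nondecreasing in $s$ and less than $1$. So $(1-\nu_j)(s_j-s)$ is strictly decreasing there, and $H$ is a homeomorphism. Scaling $\nu$ down to zero gives an isotopy to the identity. Also $H(a_0(0))=a_0(l/(l+1))$.

If $H$ fixes $x$ and $\phi x$, then $H\phi x=\phi Hx$. Otherwise there are $j\in[-J,J)$ and $s\in[0,1]$ such that $x$ is close to $a_j(s)$ and $\phi x$ is close to $a_{j+1}(s)$. Then $\phi Hx$ and $H\phi x$ are close to
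$$a_{j+1}\big(s+\nu_j(x)(s_j-s)_+\big)\qquad\text{and}\qquad a_{j+1}\big(s+\nu_{j+1}(\phi x)(s_{j+1}-s)_+\big)$$
respectively. All the errors tend to zero with $u_0$, uniformly in $x$ and $l$. By \eqref{slow} the two parameters differ by at most $1/J+2/(l+1)$. For large $l$ and small $u_0$ we get $\operatorname{dist}(H\phi,\phi H)<\eps$, which is the assertion.
\end{proof}

\begin{prop}\label{dense}
Let $g$ be admissible, let $U\subset M$ be open and nonempty, and let $\eps>0$. There are an admissible $g'$ and a homeomorphism $H$ isotopic to the identity such that
$$H(Y)\cap U\neq\emptyset,\qquad \operatorname{dist}(H\bar g'H^{-1},\bar g)<\eps .$$
\end{prop}

\begin{proof}
Choose $\delta$ and $\eta<\eta_g$ so small that $\operatorname{dist}(\overline{\sigma g_1},\bar g)<\eps/2$ for every $\delta$-sweep $\sigma$ and every admissible $g_1$ with $\rho(g,g_1)<\eta$. Take $\eta'<\eta$ from Proposition \ref{realize}. Apply Proposition \ref{paths} with tolerance $\eta'/2$ and a point $u\in N^\circ\cap q^{-1}(U)$. By equicontinuity there is $J$ such that each $q\gamma_j$ varies by less than $\eps/4$ on intervals of length $1/J$.

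Approximate the $\gamma_j$, $|j|\leq J$, in the metric $\rho$ by disjoint smooth radial arcs $A_j$ whose feet have the same $\theta$-coordinates and distinct $w$-coordinates. Put $B_j=\sigma^{-1}A_{j+1}$ for $-J\leq j<J$. If the approximation is close enough, then $\rho(gA_j,B_j)<\eta'$ and $qA_0(1)\in U$.

Proposition \ref{realize} gives an admissible $g_1$ with $g_1^{-1}(B_j(s))=\{A_j(s)\}$. Put $g'=\sigma g_1$. Lemma \ref{drag} applies to $\bar g'$ and the arcs $a_j=qA_j$, with $\eps/2$ in place of $\eps$. Since $a_0(0)\in Y$, it yields the required $H$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $M$ be a closed $2$-connected smooth manifold of dimension at least $10$, and let $f:M\to M$ be continuous. The following conditions are equivalent:
\begin{description}
\item[i)] $L(f^k)=0$ for all $k\geq1$;
\item[ii)] $f$ is homotopic to a map without periodic points;
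\item[iii)] $f$ is homotopic to a minimal map;
\item[iv)] $f$ is homotopic to a minimal, uniquely ergodic map of zero topological entropy.
\end{description}
\end{thm}

\begin{proof}
The implications iv)$\Rightarrow$iii)$\Rightarrow$ii) are obvious, and ii)$\Rightarrow$i) is the Lefschetz theorem.

Assume i). Let $\mathcal A$ be the set of maps $H\bar gH^{-1}$, where $g$ is admissible and $H$ is a homeomorphism isotopic to the identity. It is nonempty by Proposition \ref{exist}. Its closure $\overline{\mathcal A}$ in $C(M,M)$ is a complete metric space consisting of maps homotopic to $f$.

For a nonempty open set $U\subset M$ put
$$\mathcal O_U=\Big\{\phi\in\overline{\mathcal A}:\ \bigcup_{j\geq0}\phi^{-j}(U)=M\Big\}.$$
This set is open, since $M$ is compact. By Proposition \ref{converge} it contains every $H\bar gH^{-1}\in\mathcal A$ with $H(Y)\cap U\neq\emptyset$. Given $H_0\bar gH_0^{-1}\in\mathcal A$, apply Proposition \ref{dense} to $g$ and $H_0^{-1}(U)$ and conjugate by $H_0$. This shows that $\mathcal O_U$ is dense. Letting $U$ run through a countable base, we see that the minimal maps form a dense $G_\delta$ subset of $\overline{\mathcal A}$.

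Unique ergodicity is a $G_\delta$ condition. It says that each function from a countable dense subset of $C(M)$ has Birkhoff averages of arbitrarily small oscillation. Zero entropy is also a $G_\delta$ condition, because the entropy of a fixed finite open cover is upper semicontinuous in the map. Both conditions hold on $\mathcal A$ by Proposition \ref{converge}. Baire's theorem now gives iv).
\end{proof}

\begin{corl}
A closed $2$-connected smooth manifold of dimension at least $10$ admits a minimal map if and only if it admits a map without periodic points. Within this class of manifolds, the existence of a minimal map depends only on the homotopy type.
\end{corl}

\begin{exm}
Condition i) says that the nonzero eigenvalues of $f_*$ on even and on odd rational homology coincide, with multiplicities. For the map of $(S^3\times S^8)\#(S^4\times S^7)$ from the introduction both lists are $1,2,4$. So this map is homotopic to a minimal map of zero entropy. If the degrees $2,2$ on the second summand are replaced by $-2,-2$, the conclusion is the same. If they are replaced by $1,4$, then every map in the class has a fixed point.
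\end{exm}

\begin{exm}
The connected sum of $p\geq2$ copies of $S^3\times S^9$ has Euler characteristic $2-2p\neq0$. By Fuller's theorem \cite{Fu} each of its homeomorphisms has a periodic point. However, a retraction onto one of the spheres $S^9$ satisfies (L), and so it is homotopic to a minimal map.
\end{exm}

\section*{Summary}
\addcontentsline{toc}{section}{Summary}

For closed $2$-connected smooth manifolds of dimension at least $10$ we have determined which homotopy classes contain a minimal map, and hence which of these manifolds carry one. The Lefschetz numbers of the iterates are the only obstruction.

The proof has two parts. The first uses (L) to concentrate all recurrence on one circle. The second spreads this circle over the manifold, and needs the map to be reversible only along finitely many arcs at a time.

The method does not settle the general simply connected case, since a $UV^1$-map is surjective on $\pi_2$ while an arbitrary self-map need not be. The bound $n\geq10$ comes from the model map $\mu$, and we do not claim that it is optimal.

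\end{document}
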